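\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}

\title{Weak mixing implies Wilson's area law in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A lattice gauge theory confines static quarks if its Wilson loops obey an area law. For gauge groups with non-trivial center, Chatterjee deduced the area law from exponential decay of correlations in every cube, under every boundary condition, and all the way up to the boundary. In this paper, we show that in dimensions three and four it suffices to assume weak mixing, that is, that the influence of the boundary on the bulk decays exponentially. The assumption is made at a single value of the inverse coupling \(\beta\), and the conclusion is quantitative. Up to logarithmic factors, a mixing length \(\xi\) forces a string tension of at least \(\xi^{-2}\) in dimension three and at least \((1+\beta)^{-2}\xi^{-6}\) in dimension four. The proof uses a swapping argument to couple the theory containing many center vortices with the theory containing none.
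\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Wilson~\cite{w1974} proposed to study quark confinement by putting Yang--Mills theory on a lattice and asking whether the expected value of a large loop observable decays exponentially in the enclosed area. This \emph{area law} was proved at strong coupling by Osterwalder and Seiler~\cite{os1978}, and the range of couplings was recently enlarged by Cao, Nissim, and Sheffield~\cite{cns2025}. For \(SU(N)\) in dimensions three and four, it is conjectured to hold at every coupling. The same theories are conjectured to have a mass gap~\cite{jw}. It is a basic question, going back to 't~Hooft~\cite{h1978}, how the two properties are related when the gauge group has a non-trivial center.

Exponential decay of correlations in one infinite volume state does not imply the area law. For instance, at weak coupling, the four-dimensional \(\Z_2\) theory has exponential decay of correlations and obeys a perimeter law~\cite{ac2025,s1982}. The hypothesis therefore has to say something about boundary conditions. Chatterjee~\cite[Theorem~2.4]{c2021} proved the area law under the assumption that local observables have exponentially decaying covariances in every cube, uniformly in the boundary condition and in the position of the observables. He also pointed out that it is unclear whether the mass gap conjecture should be expected to include so strong a statement. Indeed, this is a \emph{strong mixing} condition. It constrains not only the bulk but also the layer next to a frozen boundary, and in dimension three or more such a layer can have a phase transition of its own~\cite{sh1986}.

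The standard condition which concerns only the bulk is \emph{weak mixing}~\cite{m1999,mos1994}. In this paper, we prove that weak mixing implies the area law in the two dimensions of physical interest.

\subsection{Preliminary notation}

Throughout, \(d \in \{3,4\}\), and distances in \(\Z^d\) are measured in the supremum norm. For \(\Lambda \subseteq \Z^d\), we let \(\partial \Lambda\) be the set of sites at distance exactly one from \(\Lambda\). The letters \(C\) and \(c\) denote positive absolute constants whose values may change from line to line.

Let \(G\) be a closed subgroup of a unitary group. A \emph{configuration} \(\sigma\) assigns an element \(\sigma_{x,i} \in G\) to the edge from \(x\) to \(x+e_i\), for all \(x \in \Z^d\) and \(1 \leq i \leq d\), and the inverse element to the reversed edge. We call \((\sigma_{x,1},\dots,\sigma_{x,d})\) the \emph{spin} at \(x\). A function is \emph{supported} in \(\Lambda\) if it depends only on the spins in \(\Lambda\). All functions are bounded and measurable, and \(\|\cdot\|\) is the supremum norm. For a plaquette \(p=(x,i,j)\) with \(i<j\), we put
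\[
\sigma_p \coloneqq \sigma_{x,i}\,\sigma_{x+e_i,j}\,\sigma_{x+e_j,i}^{-1}\,\sigma_{x,j}^{-1},
\]
and we say that \(p\) \emph{meets} \(\Lambda\) if one of the sites \(x\), \(x+e_i\), \(x+e_j\) lies in \(\Lambda\).

\subsection{Lattice gauge theory and weak mixing}

Let \(\beta \geq 0\), and let \(s \colon G \to [-1,1]\) be a continuous class function with \(s(h)=s(h^{-1})\). The Wilson action corresponds to the real part of the normalized trace. Given a finite set \(\Lambda \subseteq \Z^d\) and a configuration \(\eta\), let \(\mu_\Lambda^\eta\) be the probability measure on configurations equal to \(\eta\) outside \(\Lambda\) whose density with respect to product Haar measure is proportional to
\begin{equation}\label{eq: weight}
\exp\Bigl(\beta \sum_{p \text{ meets } \Lambda} s(\sigma_p)\Bigr).
\end{equation}
Let \(\mu_\Lambda^\eta|_\Delta\) be its marginal on the spins in \(\Delta\). Our only assumption is the following.

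\begin{enumerate}[label=\textnormal{[A]}]
\item\label{A} There are \(K,\xi \geq 1\) such that, for all finite \(\Delta \subseteq \Lambda \subseteq \Z^d\) and all \(\eta\) and \(\eta'\),
\[
\bigl\| \mu_\Lambda^\eta|_\Delta - \mu_\Lambda^{\eta'}|_\Delta \bigr\|_{TV} \leq K \sum_{x \in \Delta} e^{-\dist(x,\Lambda^c)/\xi}.
\]
\end{enumerate}
Up to a change of \(K\) and \(\xi\), this is the usual definition of weak mixing~\cite{m1999,mos1994}. It says nothing about sites close to the boundary. Under~\ref{A}, there is a unique infinite volume Gibbs measure \(\mu\), and we write \(\langle f \rangle \coloneqq \mu(f)\).

\subsection{Wilson loops}

Let \(\pi\) be an irreducible unitary representation of \(G\). A \emph{loop} \(\gamma\) is a closed nearest-neighbor path, and \(|\gamma|\) is its number of steps. The \emph{Wilson loop observable} is
\[
W_\gamma(\sigma) \coloneqq \tr \pi\Bigl(\, \prod_{e \in \gamma} \sigma_e \Bigr),
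\]
where the product is ordered along \(\gamma\). For \(a \in \Z^2\), let \(\wind_a(\gamma)\) be the winding number around \(a+(\frac12,\frac12)\) of the projection of \(\gamma\) to the first two coordinates, and let
\[
\area(\gamma) \coloneqq \bigl| \{ a \in \Z^2 \colon \wind_a(\gamma) = \pm 1 \} \bigr|.
\]
For a self-avoiding loop in the \((1,2)\)-plane, this is the enclosed area. By symmetry, any other coordinate plane could be used instead.

\subsection{Main results}

\begin{theorem}\label{theorem: main}
Let \(d \in \{3,4\}\), assume that~\ref{A} holds, and assume that \(\pi\) is non-trivial on the center of \(G\). Define
\[
w_* \coloneqq
\begin{cases}
\xi \log(2K\xi) & \text{if } d=3,\\
(1+\beta)\,\xi^3 \log^2\bigl(2K\xi(1+\beta)\bigr) & \text{if } d=4.
\end{cases}
\]
Then, for every loop \(\gamma\),
\begin{equation}\label{eq: main}
\bigl|\langle W_\gamma \rangle\bigr| \leq C \dim \pi \cdot \exp\Bigl( C\,\frac{|\gamma|}{w_*} - c\,\frac{\area(\gamma)}{w_*^2} \Bigr),
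\end{equation}
where \(C\) and \(c\) are absolute constants.
\end{theorem}

The perimeter term can be removed at the price of a smaller coefficient in front of the area.

\begin{corollary}\label{corollary: area law}
Under the assumptions of Theorem~\ref{theorem: main}, there is \(c'>0\), depending only on \(\beta\), \(K\), and \(\xi\), such that every loop \(\gamma\) which uses no edge twice satisfies
\[
\bigl|\langle W_\gamma \rangle\bigr| \leq C \dim \pi \cdot e^{-c' \area(\gamma)}.
\]
\end{corollary}

\begin{remark}
Strong mixing for cubes implies weak mixing, by the block coupling of Dobrushin and Shlosman~\cite{ds1985}; see~\cite{m1999}. In dimensions three and four, Corollary~\ref{corollary: area law} thus weakens the hypothesis of the area law in~\cite[Theorem~2.4]{c2021}. It also extends the conclusion from rectangles to general loops.
\end{remark}

\begin{remark}
Like the theorem in~\cite{c2021}, Theorem~\ref{theorem: main} is conditional, and we do not verify~\ref{A} at any new value of \(\beta\). We do not expect the power of \(\xi\) for \(d=4\) to be optimal. Finally, the proof does not cover \(d \geq 5\). The edge of a piece of a vortex has dimension \(d-3\), and we use that a defect of dimension at most one cannot carry long-range order.
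\end{remark}

\subsection{Applications}

\begin{example}[The string tension]
Let \(\gamma_{R,T}\) be the boundary of an \(R \times T\) rectangle, and let
\[
\tau \coloneqq \liminf_{R,T \to \infty} \frac{-\log |\langle W_{\gamma_{R,T}} \rangle|}{RT}
\]
be the string tension. Theorem~\ref{theorem: main} gives \(\tau \geq c/w_*^2\). If \(d=3\) and \(K\) grows at most polynomially in \(\xi\) as \(\beta \to \infty\), then \(\tau\) is at least of order \((\xi \log \xi)^{-2}\). Up to the logarithm, this is the order that dimensional analysis predicts for non-abelian theories near the continuum limit.
\end{example}

\begin{example}[Bulk transitions]
Simulations indicate that the four-dimensional \(SU(N)\) theory with Wilson action has a first order bulk transition when \(N \geq 5\), which separates weak from strong coupling~\cite{ltw2005}. Since~\ref{A} is assumed only at the coupling under consideration, such a transition is no obstacle to applying Theorem~\ref{theorem: main} on the weak coupling side.
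\end{example}

\subsection{Relation to other work}

The starting point of our proof is the method by which Forsstr\"om~\cite{f2021} computes Wilson lines in the abelian Higgs model, and which refines~\cite{flv2023}. There, two independent configurations are exchanged on clusters in a way that preserves their joint weight. This produces a coupling of a model with vortices and a model without them, under which the two agree away from the vortices. The exchange goes back to the disagreement percolation of van den Berg~\cite{b1993}. We use both the exchange and the resulting type of coupling. In~\cite{f2021}, however, the vortices are small and rare, and a Peierls estimate provides the surfaces along which one can swap. Here the vortices are inserted by hand and are arbitrarily large, and the surfaces have to be produced from~\ref{A}.

The idea of bounding a Wilson loop by an alternating sum over center vortices is due to Mack and Petkova~\cite{mp1980}, and Tomboulis and Yaffe~\cite{ty1985} proved a related inequality on the torus. These works take a bound on the free energy of a thick vortex as input. If one tries to get such a bound directly from~\ref{A}, the thickness has to grow like the logarithm of the size of the vortex, and this logarithm destroys the area law. Most of our work goes into keeping the thickness fixed. The criteria of Durhuus and Fr\"ohlich~\cite{df1980} and Chatterjee~\cite{c2021} instead use decay of correlations along slabs with frozen faces, about which~\ref{A} gives no information.

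Three further ideas are borrowed. Lemma~\ref{lemma: ratio} is a version of Alexander's passage from weak mixing to ratio weak mixing~\cite{a1998}. The principle that influence cannot travel along a one-dimensional defect is that of Martinelli, Olivieri, and Schonmann~\cite{mos1994}. Section~\ref{sec: complex} uses the division into small and large polymers of Brydges and Yau~\cite{by1990}. Bounds on complex perturbations such as the one in that section were obtained under strong mixing by Dobrushin and Shlosman~\cite{ds1987}, and under weak mixing for the Ising model by Ott~\cite{o2020}.

\subsection{Structure of paper}

In Section~\ref{sec: preliminaries}, we introduce center vortices and record a perimeter bound. In Section~\ref{sec: notation}, we fix the length scales. In Section~\ref{sec: swapping}, we use swapping to bound the influence of boundary conditions, first in the bulk and then along a twisted strip. In Section~\ref{sec: coupling}, we construct the coupling, which shows that a vortex of any size acts on distant observables like a small local perturbation. In Section~\ref{sec: complex}, we show that such perturbations can be given complex strengths. In Section~\ref{sec: proof}, we combine these results with the Schwarz lemma to gain a constant factor from each vortex that passes through the loop.

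\section{Preliminaries}\label{sec: preliminaries}

\subsection{Conditional expectations}

We write \(\E_\Lambda f(\eta) \coloneqq \mu_\Lambda^\eta(f)\). We will use the following standard facts without comment. We have \(\mu(\E_\Lambda f) = \mu(f)\), and \(\E_\Lambda \E_{\Lambda'} = \E_\Lambda\) when \(\Lambda' \subseteq \Lambda\). Factors that do not depend on the spins in \(\Lambda\) can be moved out of \(\E_\Lambda\). If \(f\) is supported in \(\Delta\), then \(\E_\Lambda f\) is supported in \((\Delta \smallsetminus \Lambda) \cup \partial \Lambda\). If \(\dist(\Lambda,\Lambda') \geq 2\), then the spins in \(\Lambda\) and \(\Lambda'\) are independent under \(\mu^\eta_{\Lambda \cup \Lambda'}\). Finally, by~\ref{A}, if \(f\) is supported in \(\Delta \subseteq \Lambda\), then
\begin{equation}\label{eq: additive mixing}
\| \E_\Lambda f - \mu(f) \| \leq 2K \|f\| \sum_{x \in \Delta} e^{-\dist(x,\Lambda^c)/\xi}.
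\end{equation}

\subsection{Center vortices}

By Schur's lemma, \(\pi\) maps the center of \(G\) to a group of scalars, which by assumption is non-trivial. We can therefore fix a central element \(\zeta\) such that
\begin{equation}\label{eq: omega}
\pi(\zeta) = \omega \cdot \mathrm{Id}, \qquad |1-\omega| \geq 1.
\end{equation}

We identify the plaquette \((x,1,2)\) with the site \(x\). Given a set \(S\) of such plaquettes, the model \emph{twisted by \(\zeta\) on \(S\)} is obtained by replacing \(s(\sigma_p)\) with \(s(\zeta\sigma_p)\) in~\eqref{eq: weight} for all \(p \in S\). Its conditional expectations are denoted by \(\E^S_\Lambda\), and they depend only on the plaquettes of \(S\) that meet \(\Lambda\). When \(S\) is finite, we let
\[
\Omega_S \coloneqq \exp\Bigl( \beta \sum_{p \in S} \bigl( s(\zeta\sigma_p) - s(\sigma_p) \bigr) \Bigr), \qquad \mu^S(f) \coloneqq \frac{\mu(f\Omega_S)}{\mu(\Omega_S)}.
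\]
Then \(\mu^S\) is a Gibbs measure for the twisted model, \(\Omega_S\) is supported in \(\hat S \coloneqq S \cup (S+e_1) \cup (S+e_2)\), and \(|\log \Omega_S| \leq 2\beta|S|\).

For \(a \in \Z^2\), we call \(\Sigma_a \coloneqq \{a\} \times \Z^{d-2}\) the \emph{sheet} at \(a\). Twisting a whole sheet creates a \emph{center vortex}. Let \(\theta_a\) be the map that multiplies \(\sigma_{x,2}\) by \(\zeta\) whenever \(x_1>a_1\) and \(x_2=a_2\), and leaves all other edges unchanged.

\begin{lemma}\label{lemma: change of variables}
Let \(S \subseteq \Sigma_a\). Then \(\theta_a\) carries the model twisted by \(\zeta\) on \(S\) to the model twisted by \(\zeta^{-1}\) on \(\Sigma_a \smallsetminus S\). Moreover, \(W_\gamma(\theta_a \sigma) = \omega^{\wind_a(\gamma)} W_\gamma(\sigma)\) for every loop \(\gamma\).
\end{lemma}

\begin{proof}
A plaquette in \(\Sigma_a\) contains exactly one modified edge, and traverses it in the positive direction. Any other plaquette contains either no modified edge, or two that are traversed in opposite directions. Since \(\zeta\) is central, \((\theta_a\sigma)_p\) equals \(\zeta \sigma_p\) if \(p \in \Sigma_a\), and \(\sigma_p\) otherwise. As \(\theta_a\) preserves Haar measure, the first claim follows. The second claim holds because the signed number of modified edges in \(\gamma\) is \(\wind_a(\gamma)\).
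\end{proof}

The map \(\theta_a\) acts on each spin separately, and hence preserves supports. In particular, every mixing estimate for the untwisted model also holds for the model twisted on all of \(\Sigma_a\).

\subsection{A perimeter bound}

The following bound is well known~\cite{sy1982}.

\begin{lemma}\label{lemma: perimeter}
If \(\gamma\) uses no edge twice, then \(|\langle W_\gamma \rangle| \leq \dim \pi \cdot \exp\bigl(-e^{-4d\beta}|\gamma|/(6d)\bigr)\).
\end{lemma}

\begin{proof}
An edge shares a plaquette with fewer than \(6d\) edges, itself included. We can thus pick at least \(|\gamma|/(6d)\) edges of \(\gamma\) of which no two share a plaquette. Given all other edges, these are independent, and each has density at least \(e^{-4d\beta}\) with respect to Haar measure. Since \(\pi\) has Haar integral zero, the conditional mean of each corresponding matrix \(\pi(\sigma_e)\) has operator norm at most \(1-e^{-4d\beta}\). Multiplying these bounds proves the lemma.
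\end{proof}

\section{Additional notation and standing assumptions}\label{sec: notation}

From now on, we assume that~\ref{A} holds. Let \(A_0\) be a large absolute constant, which will be chosen in Section~\ref{sec: proof}. If \(d=3\), we define
\[
\lambda \coloneqq \log(2K\xi), \qquad g \coloneqq \lceil A_0\xi\lambda \rceil, \qquad w \coloneqq 3g, \qquad n \coloneqq 1.
\]
If \(d=4\), we define
\[
\lambda \coloneqq \log\bigl(2K\xi(1+\beta)\bigr), \quad g \coloneqq \lceil A_0\xi\lambda \rceil, \quad w \coloneqq 3\bigl\lceil 10^4 (1+\beta)\xi g^2 \bigr\rceil, \quad n \coloneqq 3\bigl\lceil e^{200(1+\beta)g^2} \bigr\rceil.
\]
For fixed \(A_0\), the ratio \(w/w_*\) is bounded above and below by constants. If \(d=4\) and \(A_0\) is large, then \(12g \leq w \leq n\). Most of our error terms will be bounded by multiples of
\[
\mathcal{E} \coloneqq K\xi^5 w^3 \bigl( n e^{-w/(16\xi)} + e^{-g/(4\xi)} \bigr).
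\]

\begin{lemma}\label{lemma: scales}
As \(A_0 \to \infty\), we have \(g \to \infty\) and \(\mathcal{E} \to 0\), uniformly in \(K\), \(\xi\), and \(\beta\).
\end{lemma}

\begin{proof}
If \(d=4\), then \(n e^{-w/(16\xi)} \leq 6e^{-1675(1+\beta)g^2} \leq e^{-g/(4\xi)}\). Hence, in both dimensions, \(\mathcal{E} \leq 2K\xi^5w^3e^{-3A_0\lambda/16}\). Each of \(K\), \(\xi\), \(\lambda\), and (if \(d=4\)) \(1+\beta\) is at most \(e^\lambda\), so \(K\xi^5w^3 \leq CA_0^6e^{24\lambda}\). Since \(\lambda \geq \log 2\), both claims follow.
\end{proof}

Put \(\ell_1=\ell_2=\ell_3=w\) and, if \(d=4\), put \(\ell_4=n\). For \(k \in \Z^d\), the \emph{block} with index \(k\) is the set \(\prod_i [k_i\ell_i,(k_i+1)\ell_i) \cap \Z^d\). It has \(w^3n\) sites. A \emph{tile} is a non-empty intersection of a sheet and a block, and its index is \((k_3,\dots,k_d)\). The \emph{box} of a tile \(T\) is
\[
\Lambda(T) \coloneqq \{ x \in \Z^d \colon \text{there is } y \in T \text{ with } |x_i-y_i| \leq \ell_i/3 \text{ for all } i \}.
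\]
If \(d=4\), the \emph{strip} of \(T\) is the union of the tiles in the same sheet that have the same value of \(k_3\). It has width \(w\) and is infinite in the fourth direction.

\section{Two swapping arguments}\label{sec: swapping}

In this section, we compare the expected values of a non-negative function under two boundary conditions, up to a factor close to one. Both proofs consider two independent configurations and exchange their parts inside a separating surface.

\subsection{Swapping in the bulk}

For finite sets \(\Delta \subseteq \Lambda\), let
\[
J(\Delta,\Lambda) \coloneqq C_0 K \xi^d \sum_{y \in \Delta} e^{-\dist(y,\Lambda^c)/(4\xi)},
\]
where \(C_0 \geq 2\) is an absolute constant determined by the next proof.

\begin{lemma}\label{lemma: ratio}
Assume that \(J \coloneqq J(\Delta,\Lambda) \leq 1\), and let \(f \geq 0\) be supported in \(\Delta\). Then \(\E_\Lambda f(\eta) \leq e^J\, \E_\Lambda f(\eta')\) for all \(\eta\) and \(\eta'\). In particular, \(e^{-J}\mu(f) \leq \E_\Lambda f \leq e^J \mu(f)\).
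\end{lemma}

\begin{proof}
Write \(D(x) \coloneqq \dist(x,\Lambda^c)\). Since \(J \leq 1\), we have \(D(y) \geq 3\) for all \(y \in \Delta\). Let
\[
I \coloneqq \{x \colon \dist(x,\Delta) \leq D(x)\}, \qquad M \coloneqq \partial I,
\]
and note that \(\Delta \subseteq I \subseteq \Lambda\). If \(x \in M\) and \(y\) is a closest point of \(\Delta\), then \(D(x) < |x-y| \leq D(x)+2\), and so \(D(y) \leq 2D(x)+2\). It follows that \(M \subseteq \Lambda \smallsetminus \Delta\), and that
\[
\dist\bigl(x,(\Lambda \smallsetminus \Delta)^c\bigr) = D(x) \geq \tfrac12|x-y| + \tfrac14 D(y) - \tfrac32 .
\]
We apply~\ref{A} to \(M \subseteq \Lambda \smallsetminus \Delta\) and sum first over \(x\) and then over \(y\). If \(C_0\) is large enough, this shows that any two boundary conditions for \(\Lambda \smallsetminus \Delta\) give marginals on \(M\) at total variation distance at most \(J/4\).

Let \(Z(\chi,\eta)\) be the integral of~\eqref{eq: weight} over the spins in \(\Lambda \smallsetminus \Delta\), when the spins in \(\Delta\) are \(\chi\) and those outside \(\Lambda\) are \(\eta\). Let \(p_{\chi,\eta}(m)\) be the corresponding marginal density on \(M\). No plaquette meets both \(I\) and \((I \cup M)^c\), so \(Z(\chi,\eta)p_{\chi,\eta}(m)\) is a function of \((\chi,m)\) times a function of \((m,\eta)\). When two configurations agree on \(M\), we can therefore exchange their inner parts:
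\[
Z(\chi,\eta)Z(\chi',\eta')\, p_{\chi,\eta}(m)\,p_{\chi',\eta'}(m) = Z(\chi,\eta')Z(\chi',\eta)\, p_{\chi,\eta'}(m)\,p_{\chi',\eta}(m).
\]
Take square roots and integrate over \(m\). For any two of these densities \(p\) and \(p'\), we have \(1-J/4 \leq \int \min(p,p') \leq \int \sqrt{pp'} \leq 1\). Since \((1-J/4)^{-2} \leq e^J\), we obtain
\[
Z(\chi,\eta)Z(\chi',\eta') \leq e^J Z(\chi,\eta')Z(\chi',\eta).
\]
Multiplying by \(f(\chi)\) and integrating over \(\chi\) and \(\chi'\) gives the first claim. The second follows by averaging over one of the boundary conditions.
\end{proof}

\subsection{Swapping along a twisted strip}

The next result is needed only when \(d=4\). It does not follow directly from Lemma~\ref{lemma: ratio}, since the two edges of a twisted strip cannot be removed by a change of variables, and they connect the tile to the boundary of its box.

\begin{proposition}\label{proposition: strip}
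Let \(d=4\) and \(\varepsilon>0\), and let \(A_0\) be sufficiently large, depending only on \(\varepsilon\). Let \(T\) be a tile, and let \(\E^*\) refer to the model twisted by \(\zeta\), or by \(\zeta^{-1}\), on the strip of \(T\). If \(f \geq 0\) is supported in \(\hat T\), then
\[
\E^*_{\Lambda(T)} f(\eta) \leq e^{\varepsilon}\, \E^*_{\Lambda(T)} f(\eta') \quad \text{for all } \eta \text{ and } \eta'.
\]
\end{proposition}

\begin{proof}
The proof uses only that \(\zeta\) is central, so we may assume that the twist is by \(\zeta\). By translation, we may also assume that the strip is \(\mathcal{R} = \{x \in \Sigma_0 \colon 0 \leq x_3 < w\}\) and that \(T = \{x \in \mathcal{R} \colon 0 \leq x_4<n\}\). We write \(\Lambda \coloneqq \Lambda(T)\).

\emph{Step 1: The cost of a cut.} Let \(m \coloneqq \lfloor n/(30g) \rfloor -1\). Put \(t_j \coloneqq 10gj\) for \(-m \leq j \leq -1\), and \(t_j \coloneqq n+10gj\) for \(1 \leq j \leq m\). For each such \(j\), define
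\begin{align*}
\Gamma_j &\coloneqq \{x \in \mathcal{R} \colon |x_4-t_j| \leq 2g\}, \\
H_j &\coloneqq \{x \in \Gamma_j \colon 2g \leq x_3 < w-2g\}, \\
\Lambda_j &\coloneqq \{x \colon \dist(x,H_j) \leq g\},\\
N_j &\coloneqq \{x \colon |x_1|,|x_2| \leq g+1,\ 0 \leq x_3<w,\ |x_4-t_j| \leq 3g+1\}.
\end{align*}
The sets \(N_j\) are pairwise disjoint subsets of \(\Lambda \smallsetminus \hat T\), and \(N_j\) contains \(\hat\Gamma_j\), \(\Lambda_j\), and \(\partial\Lambda_j\). Multiplying the weight by \(\Omega_{\Gamma_j}^{-1}\) removes the twist on \(\Gamma_j\), and thus cuts the strip in two.

Every plaquette of \(\Sigma_0\) that meets \(\Lambda_j\) belongs to \(\mathcal{R}\). By Lemma~\ref{lemma: change of variables}, Lemma~\ref{lemma: ratio} therefore applies to \(\E^*_{\Lambda_j}\). Since
\[
J(\hat H_j,\Lambda_j) \leq CK\xi^4 wg\, e^{-g/(4\xi)} \leq C\mathcal{E} \leq 1,
\]
any two values of \(\E^*_{\Lambda_j}\Omega_{H_j}^{-1}\) differ by a factor of at most \(e\). The set \(\Gamma_j \smallsetminus H_j\) has at most \(20g^2\) plaquettes, so \(|\log \Omega_{\Gamma_j \smallsetminus H_j}| \leq 40\beta g^2\). Consequently, there is a constant \(\kappa_j>0\) such that the functions
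\[
f_j \coloneqq \kappa_j \Omega_{\Gamma_j}^{-1} \quad \text{and} \quad h_j \coloneqq \E^*_{\Lambda_j} f_j
\]
satisfy \(q \leq h_j \leq 1\), where \(q \coloneqq e^{-80\beta g^2-1}\). Both functions are supported in \(N_j\).

\emph{Step 2: Two copies have common cuts.} For a set \(X\) of indices and \(F \in \{1,f\}\), let
\begin{equation}\label{eq: cut weights}
Z_F(X,\eta) \coloneqq \E^*_\Lambda\Bigl[ F \prod_{j \in X} f_j \prod_{j \notin X}(1-h_j) \Bigr](\eta) = \E^*_\Lambda\Bigl[ F \prod_{j \in X} h_j \prod_{j \notin X}(1-h_j) \Bigr](\eta).
\end{equation}
The two expressions agree since \(f_j\) is the only factor that depends on the spins in \(\Lambda_j\). By the second expression, \(\sum_X Z_F(X,\eta) = \E^*_\Lambda F(\eta)\), and we can think of \(X\) as a random set which, given the configuration, contains each \(j\) independently with probability \(h_j\).

We call a pair \((X,X')\) \emph{good} if \(X \cap X'\) contains both a negative and a positive index. Given two configurations, each index lies in \(X \cap X'\) independently with probability at least \(q^2\). Hence
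\begin{equation}\label{eq: good pairs}
\sum_{(X,X') \text{ good}} Z_f(X,\eta)\,Z_1(X',\eta') \geq \bigl(1-2e^{-mq^2}\bigr)\, \E^*_\Lambda f(\eta).
\end{equation}
By the choice of \(n\), we have \(mq^2 \geq e^{200g^2-2}/(20g)\).

\emph{Step 3: The swap.} Given a good pair, let \(j_-\) be the largest negative and \(j_+\) the smallest positive index in \(X \cap X'\). We call the indices strictly between \(j_-\) and \(j_+\) \emph{inner}. Let \((\tilde X,\tilde X')\) be obtained by exchanging the inner parts of \(X\) and \(X'\). The intersection is unchanged, so this map is an involution on good pairs.

Fix \(j_\pm\), and consider any \(X\) that contains both. In terms of the untwisted model, the first expression in~\eqref{eq: cut weights} reads
\[
Z_F(X,\eta) = \frac{\E_\Lambda[Y^{\mathrm{in}}\, Y^{\mathrm{out}}](\eta)}{\E_\Lambda[\Omega_{\mathcal{R} \cap \Lambda}](\eta)}, \qquad Y^{\mathrm{in}}\, Y^{\mathrm{out}} = F\, \Omega_{(\mathcal{R} \cap \Lambda) \smallsetminus \bigcup_{j \in X}\Gamma_j} \prod_{j \in X}\kappa_j \prod_{j \notin X}(1-h_j).
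\]
Here \(Y^{\mathrm{in}} \geq 0\) consists of \(F\), the factors with an inner index, and the factors coming from plaquettes between \(\Gamma_{j_-}\) and \(\Gamma_{j_+}\), while \(Y^{\mathrm{out}} \geq 0\) consists of the remaining factors. The function \(Y^{\mathrm{in}}\) is determined by \(F\) and the inner part of \(X\), and it is supported in
\[
\Delta \coloneqq \{x \colon |x_1|,|x_2| \leq g+1,\ 0 \leq x_3<w,\ t_{j_-}+2g<x_4<t_{j_+}-2g\}.
\]
The function \(Y^{\mathrm{out}}\) is determined by the rest of \(X\), and it does not depend on the spins in
\[
\Lambda' \coloneqq \{x \in \Lambda \colon t_{j_-}-2g \leq x_4 \leq t_{j_+}+2g\}.
\]
A site of \(\Delta\) at distance \(i\) from the nearer end of \(\Delta\), in the fourth direction, is at distance at least \(\min(w/4,4g+i)\) from the complement of \(\Lambda'\). Thus
\[
J \coloneqq J(\Delta,\Lambda') \leq CK\xi^4w^3\bigl( ne^{-w/(16\xi)} + \xi e^{-g/\xi} \bigr) \leq C\mathcal{E}.
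\]
Applying Lemma~\ref{lemma: ratio} to \(\E_{\Lambda'}Y^{\mathrm{in}}\), we see that \(Z_F(X,\eta)\) is within a factor \(e^{J}\) of
\[
\mu(Y^{\mathrm{in}}) \cdot \frac{\E_\Lambda[Y^{\mathrm{out}}](\eta)}{\E_\Lambda[\Omega_{\mathcal{R} \cap \Lambda}](\eta)}.
\]
The first factor does not involve \(\eta\), and the second involves neither \(F\) nor the inner part of \(X\). For every good pair, we therefore have
\[
Z_f(X,\eta)\,Z_1(X',\eta') \leq e^{C\mathcal{E}} Z_1(\tilde X,\eta)\,Z_f(\tilde X',\eta').
\]
Summing over good pairs and using~\eqref{eq: good pairs}, we get \((1-2e^{-mq^2})\E^*_\Lambda f(\eta) \leq e^{C\mathcal{E}}\E^*_\Lambda f(\eta')\). The proposition now follows from Lemma~\ref{lemma: scales}.
\end{proof}

\section{A coupling between the models with and without vortices}\label{sec: coupling}

In this section, we turn a slightly tilted sample of the untwisted model into a sample of the twisted model, by modifying it only near the sheets. To have a source of randomness, we attach to each site \(x\) a uniform variable \(u_x \in [0,1]\), independently of everything else, and let \(\nu\) be the joint law of \((\sigma,u)\) when \(\sigma \sim \mu\). From now on, \(u_x\) is regarded as part of the spin at \(x\), and \(\E_\Lambda\) also integrates over \((u_x)_{x \in \Lambda}\). Then~\eqref{eq: additive mixing} holds with \(\nu\) in place of \(\mu\).

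\begin{proposition}\label{proposition: coupling}
Let \(\varepsilon>0\), and let \(A_0\) be sufficiently large, depending only on \(\varepsilon\). Let \(\mathcal{A} \subseteq \Z^2\) be a finite set of points at mutual distance at least \(2w\), and let \(r \geq 4\). Then, for each \(a \in \mathcal{A}\), there are a finite union of tiles \(S_a \subseteq \Sigma_a\) and a real function \(U_a = \sum_{T \subseteq S_a} U_T\) of \((\sigma,u)\), the sum being over tiles, such that the following hold.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item \(S_a\) contains all tiles of \(\Sigma_a\) whose index has norm at most \(r-4\).
\item \(\|U_T\| \leq \varepsilon\), and \(U_T\) is supported in the cube of \(15^d\) blocks centered at the block of \(T\).
\item Let \(F\) be a function of \(\sigma\) supported in \(\{x \colon \dist((x_1,x_2),\mathcal{A})>w\}\). Let \(I \subseteq \mathcal{A}\), and put \(S_I \coloneqq \bigcup_{a \in I}S_a\). Then
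\[
\mu^{S_I}(F) = \frac{\nu\bigl(F e^{\sum_{a \in I}U_a}\bigr)}{\nu\bigl(e^{\sum_{a \in I}U_a}\bigr)}.
\]
\end{enumerate}
\end{proposition}

We will twist the tiles in \(2^{d-2}\) rounds. If \(d=3\), a tile has \emph{class} 1 if \(k_3\) is even, and class 2 otherwise. If \(d=4\), a tile has class 1, 2, 3, or 4 according to whether \((k_3,k_4)\) is (even, even), (even, odd), (odd, even), or (odd, odd). A tile of class \(j\) is \emph{used} if its index has norm at most \(r-j\). Let \(S_a^j\) be the union of the used tiles in \(\Sigma_a\) of class at most \(j\), with \(S_a^0 = \emptyset\). Note that all neighbors of a used tile that have a lower class are also used.

\begin{lemma}\label{lemma: one tile}
Let \(\varepsilon\) and \(A_0\) be as in Proposition~\ref{proposition: coupling}, and let \(T \subseteq \Sigma_a\) be a used tile of class \(j\). Then there are a constant \(\kappa_T>0\) and a function \(v_T\) supported in \(\partial\Lambda(T)\) such that \(0 \leq v_T \leq \varepsilon\) and
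\[
\E^{S_a^{j-1}}_{\Lambda(T)}\Omega_T = \kappa_T\, e^{v_T}.
\]
\end{lemma}

\begin{proof}
We need to show that any two values of the left-hand side differ by a factor of at most \(e^\varepsilon\). Among the tiles of \(\Sigma_a\), only \(T\) and its neighbors contain plaquettes that meet \(\Lambda(T)\), and \(T\) is the only one of these that has class \(j\). Hence
\begin{equation}\label{eq: before and after}
\E^{S_a^{j-1}}_{\Lambda(T)}\Omega_T = \Bigl( \E^{S_a^{j}}_{\Lambda(T)}\Omega_T^{-1} \Bigr)^{-1},
\end{equation}
and we may work with either side. We also note that \(J(\hat T,\Lambda(T)) \leq CK\xi^d wn\, e^{-w/(12\xi)} \leq C\mathcal{E}\).

If \(j=1\), the left-hand side of~\eqref{eq: before and after} is computed in the untwisted model, and we apply Lemma~\ref{lemma: ratio}. If \(j=2^{d-2}\), the right-hand side is computed in the model twisted on all of \(\Sigma_a\), and we apply Lemmas~\ref{lemma: change of variables} and~\ref{lemma: ratio}. This covers \(d=3\).

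Now let \(d=4\). If \(j=2\), the right-hand side is computed in the model twisted on the strip of \(T\), and we apply Proposition~\ref{proposition: strip}. If \(j=3\), the left-hand side is computed in the model twisted on the complement in \(\Sigma_a\) of the strip of \(T\). By Lemma~\ref{lemma: change of variables}, this is equivalent to the model twisted by \(\zeta^{-1}\) on the strip, and we again apply Proposition~\ref{proposition: strip}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition: coupling}]
Let \(S_a \coloneqq S_a^{2^{d-2}}\), so that (i) holds. For each used tile \(T \subseteq \Sigma_a\), of class \(j\) say, fix a site \(x_T \in T\). By the randomization lemma~\cite[Lemma~3.22]{k2002}, there is a measurable map \(\Psi_T\) which resamples the edge variables in \(\Lambda(T)\) from their conditional law in the model twisted on \(S_a^j\), using only \(u_{x_T}\) and the values of \(\sigma\) on \(\partial\Lambda(T)\).

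Fix \(I \subseteq \mathcal{A}\), and let \(\mathcal{T}_j\) be the set of used tiles of class \(j\) in the sheets \(\Sigma_a\) with \(a \in I\). The boxes of the tiles in \(\mathcal{T}_j\) are at mutual distance at least two. Put \(\sigma^0 \coloneqq \sigma\), and let \(\sigma^j\) be obtained from \(\sigma^{j-1}\) by applying \(\Psi_T\) for all \(T \in \mathcal{T}_j\). For \(T \in \mathcal{T}_j\), define
\[
U_T(\sigma,u) \coloneqq v_T(\sigma^{j-1}).
\]
Boxes belonging to different sheets are at distance at least two, so \(U_T\) does not depend on the choice of \(I\). The set \(\Lambda(T) \cup \partial\Lambda(T)\) lies within one block of the block of \(T\). Each of the at most three earlier rounds therefore extends the range of dependence by at most two blocks, and \(U_T\) depends only on the blocks within seven steps of the block of \(T\). This proves (ii).

To prove (iii), write \(S^j \coloneqq \bigcup_{a \in I}S_a^j\) and \(\Lambda^j \coloneqq \bigcup_{T \in \mathcal{T}_j}\Lambda(T)\). No plaquette meets two of the boxes in \(\Lambda^j\), and no box is met by a plaquette of another sheet. Conditioning on the spins outside \(\Lambda^j\) and using Lemma~\ref{lemma: one tile}, we find that for every function \(F\) of \(\sigma\),
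\[
\mu^{S^j}(F) \propto \mu^{S^{j-1}}\Bigl( F \prod_{T \in \mathcal{T}_j}\Omega_T \Bigr) \propto \mu^{S^{j-1}}\Bigl( e^{\sum_{T \in \mathcal{T}_j}v_T}\; \E^{S^j}_{\Lambda^j}F \Bigr),
\]
where the constants of proportionality do not depend on \(F\). The function \(\E^{S^j}_{\Lambda^j}F\) is the average over \(u\) of the value of \(F\) after round \(j\). Since different rounds use different variables \(u_x\), iterating gives
\[
\mu^{S_I}(F) \propto \nu\Bigl( e^{\sum_{a \in I}U_a}\, F\bigl(\sigma^{2^{d-2}}\bigr) \Bigr).
\]
The last configuration agrees with \(\sigma\) outside the boxes, and hence on the support of any \(F\) as in (iii). Taking \(F=1\) identifies the constant.
\end{proof}

\section{Small complex perturbations}\label{sec: complex}

In this section, we show that the functions \(U_a\) can be multiplied by complex numbers without losing control of the expected values.

Let \(L \coloneqq 2^{d+3}\). For \(k \geq 0\), we define \emph{\(k\)-blocks} in the same way as blocks, but with side lengths \(L^k\ell_i\). Two \(k\)-blocks are \emph{adjacent} if their indices are at distance one. A \emph{\(k\)-polymer} \(P\) is a finite connected union of \(k\)-blocks, and \(|P|\) denotes the number of these blocks. A \emph{\(k\)-interaction} is a finite family \(V=(V_P)\) of complex functions of \((\sigma,u)\), indexed by \(k\)-polymers, such that \(V_P\) is supported in \(P\). We also write \(V\) for the function \(\sum_P V_P\), and we let
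\[
\|V\|_{k,\alpha} \coloneqq \sup_B \sum_{P \supseteq B} e^{\alpha|P|}\|V_P\|,
\]
where the supremum is over all \(k\)-blocks \(B\).

\begin{proposition}\label{proposition: complex}
There is an absolute constant \(\delta_0 \in (0,1)\) such that, if \(\mathcal{E} \leq \delta_0\), then the following hold for every \(0\)-interaction \(V\).
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If \(\|V\|_{0,1} \leq \delta_0\), then \(\nu(e^V) \neq 0\).
\item If \(\|V\|_{0,1} \leq \delta_0/2\) and \(F\) is supported in a \(0\)-polymer \(P\), then
\[
\Bigl| \frac{\nu(Fe^V)}{\nu(e^V)} \Bigr| \leq \frac{4}{\delta_0}\, e^{|P|}\,\|F\|.
\]
\end{enumerate}
\end{proposition}

The proof consists of iterating the following lemma. In the lemma, each term of \(V\) is replaced by its conditional expectation in a region chosen for that term, so that no estimate up to a boundary is needed.

\begin{lemma}\label{lemma: one step}
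There is an absolute constant \(\delta_0 \in (0,1)\) such that the following holds if \(\mathcal{E} \leq \delta_0\). Let \(V\) be a \(k\)-interaction with \(\delta \coloneqq \|V\|_{k,1} \leq \delta_0\). Then there are a complex number \(b\) with \(|b| \leq \sum_P\|V_P\|\) and a \((k+1)\)-interaction \(V'\) such that
\[
\nu(e^V) = e^b\, \nu(e^{V'}) \quad \text{and} \quad \|V'\|_{k+1,1} \leq \delta/2.
\]
Moreover, each \((k+1)\)-block in a polymer of \(V'\) contains a \(k\)-block that belongs to, or is adjacent to, a polymer of \(V\).
\end{lemma}

\begin{proof}
We may assume that \(\delta>0\). Fix an integer \(D\) with \(L^de^{2^d}e^{-3D/4} \leq 1/4\), and call a \(k\)-polymer \(P\) \emph{small} if \(|P| \leq D\). The constants \(C\) below may depend on \(D\), but not on \(\delta_0\).

\emph{Step 1: Averaging a small term.} For small \(P\), let \(\Lambda_P \coloneqq \{x \colon \dist(x,P) \leq L^kw/2\}\), and let \(P^*\) be the union of \(P\) and all adjacent \(k\)-blocks. Then \(\E_{\Lambda_P}V_P\) is supported in \(P^*\). If \(\delta_0\) is small, then \(\mathcal{E} \leq \delta_0\) implies that \(w/(2\xi) \geq d\), so that \(L^{kd}e^{-L^kw/(2\xi)}\) is decreasing in \(k\). By~\eqref{eq: additive mixing}, we thus have
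\begin{equation}\label{eq: contraction}
\|\E_{\Lambda_P}V_P - \nu(V_P)\| \leq 2KD\, w^3n\, L^{kd}e^{-L^kw/(2\xi)}\|V_P\| \leq 2D\delta_0\|V_P\|.
\end{equation}
Let \(\varphi_P \coloneqq V_P - \E_{\Lambda_P}V_P\). Then
\begin{equation}\label{eq: orthogonality}
\nu(\varphi_P F) = 0 \quad \text{whenever } F \text{ does not depend on the spins in } P^*.
\end{equation}

\emph{Step 2: A flow which preserves the partition function.} For \(t \in [0,1]\), let \(V^0(t)\) be the interaction obtained from \(V\) by replacing each small term \(V_P\) by the term \((1-t)V_P\), indexed by \(P\), and the term \(t\,\E_{\Lambda_P}V_P\), indexed by \(P^*\). Here and below, terms with the same index are added. As a function, \(V^0(t) = V - t\sum_{P \text{ small}}\varphi_P\), and we have \(\|V^0(t)\|_{k,1} \leq C\delta\). Let \(V(t) \coloneqq V^0(t)+R(t)\), where \(R(0)=0\) and
\begin{equation}\label{eq: flow}
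\frac{d}{dt}R_Y(t) = -\sum_{P \text{ small}}\ \sum_{i \geq 1}\frac{(-1)^i}{i!} \sum_{Q_1,\dots,Q_i} \varphi_P\, V_{Q_1}(t)\cdots V_{Q_i}(t).
\end{equation}
The last sum is over polymers that each intersect \(P^*\) and satisfy \(P^* \cup Q_1 \cup \dots \cup Q_i = Y\). Only unions of polymers of \(V^0(t)\) occur. Hence~\eqref{eq: flow} is a finite system of differential equations in spaces of bounded functions, and its right-hand side is Lipschitz on bounded sets.

Write \(V^P(t) \coloneqq \sum_{Q \cap P^* \neq \emptyset}V_Q(t)\). Summing~\eqref{eq: flow} over \(Y\) gives \(\frac{d}{dt}V(t) = -\sum_{P \text{ small}}\varphi_P e^{-V^P(t)}\). Since \(V(t)-V^P(t)\) does not depend on the spins in \(P^*\), it follows from~\eqref{eq: orthogonality} that
\begin{equation}\label{eq: invariance}
\frac{d}{dt}\nu\bigl(e^{V(t)}\bigr) = -\sum_{P \text{ small}}\nu\bigl(\varphi_P\, e^{V(t)-V^P(t)}\bigr) = 0
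\end{equation}
for as long as the solution exists.

\emph{Step 3: The remainder is of second order.} Let \(\alpha \coloneqq \alpha(t) \coloneqq 1/2-t/4\). For a \(k\)-block \(B\), put
\[
\rho_B(t) \coloneqq \sum_{Y \supseteq B}e^{\alpha|Y|}\|R_Y(t)\|, \qquad \tilde\rho_B(t) \coloneqq \sum_{Y \supseteq B}|Y|\,e^{\alpha|Y|}\|R_Y(t)\|.
\]
Consider an interval \([0,t_0]\) on which \(\rho_B \leq \delta\) for all \(B\). On this interval, if \(\delta_0\) is small, then for all small \(P\) and all \(k\)-blocks \(B'\),
\[
\sum_{Q \cap P^* \neq \emptyset}e^{\alpha|Q|}\|V_Q(t)\| \leq C\delta \leq 1 \quad \text{and} \quad \sum_{P' \text{ small} \colon (P')^* \supseteq B'}e^{|(P')^*|}\|\varphi_{P'}\| \leq C\delta.
\]
In~\eqref{eq: flow}, we have \(|Y| \leq |P^*|+|Q_1|+\dots+|Q_i|\), and if \(B \subseteq Y\), then \(B\) lies in \(P^*\) or in one of \(Q_1,\dots,Q_i\). Terms of the first kind contribute at most \(C\delta^2\) to the sum below. For terms of the second kind, we fix the polymer \(Q \supseteq B\), then a block of \(Q\) that lies in \(P^*\), and then sum over \(P\) and the other polymers. This gives
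\[
\sum_{Y \supseteq B}e^{\alpha|Y|}\Bigl\|\frac{d}{dt}R_Y\Bigr\| \leq C\delta^2 + C\delta\sum_{Q \supseteq B}|Q|\,e^{\alpha|Q|}\|V_Q(t)\| \leq C\delta^2 + C\delta\,\tilde\rho_B,
\]
where we used \(|Q|e^{\alpha|Q|} \leq e^{|Q|}\) for the terms of \(V^0(t)\). The function \(\rho_B\) is Lipschitz. Since \(\alpha'=-1/4\), it follows that for small \(\delta_0\) and almost every \(t \in [0,t_0]\),
\[
\frac{d}{dt}\rho_B \leq -\tfrac14\tilde\rho_B + C\delta^2 + C\delta\,\tilde\rho_B \leq C\delta^2.
\]
Thus \(\rho_B \leq C\delta^2 \leq \delta/2\) on \([0,t_0]\). By continuity, the solution exists on all of \([0,1]\), and \(\|R(1)\|_{k,1/4} \leq C\delta^2\).

\emph{Step 4: Changing scale.} Let \(b \coloneqq \sum_{P \text{ small}}\nu(V_P)\), and let \(V''\) be obtained from \(V(1)\) by subtracting \(\nu(V_P)\) from each term \(\E_{\Lambda_P}V_P\). By~\eqref{eq: invariance}, we have \(\nu(e^V)=e^b\nu(e^{V''})\). The interaction \(V''\) consists of the terms of \(V\) that are not small, the terms bounded in~\eqref{eq: contraction}, and \(R(1)\). Hence
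\[
\|V''\|_{k,1/4} \leq \bigl(e^{-3D/4}+C\delta_0\bigr)\delta.
\]
For a \(k\)-polymer \(Y\), let \(\bar Y\) be the smallest \((k+1)\)-polymer that contains it, and let \(V'\) be obtained by indexing each term \(V''_Y\) by \(\bar Y\). The blocks of \(Y\) can all be visited by a walk with at most \(2|Y|\) terms, and any \(L\) consecutive terms of this walk lie in at most \(2^d\) different \((k+1)\)-blocks. Therefore \(|\bar Y| \leq 2^d(2|Y|/L+1) = |Y|/4+2^d\), and so
\[
\|V'\|_{k+1,1} \leq L^de^{2^d}\|V''\|_{k,1/4} \leq \bigl(\tfrac14+C\delta_0\bigr)\delta \leq \delta/2
\]
if \(\delta_0\) is small. The claim about the polymers of \(V'\) is clear from the construction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition: complex}]
Iterating Lemma~\ref{lemma: one step}, we obtain \(k\)-interactions \(V^{(k)}\) and numbers \(b_k\) such that \(\|V^{(k)}\|_{k,1} \leq 2^{-k}\delta_0\) and
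\[
\nu(e^V) = e^{b_0+\dots+b_{k-1}}\,\nu\bigl(e^{V^{(k)}}\bigr).
\]
Let \(N_0\) be the number of blocks covered by the polymers of \(V\). In step \(k\), the covered region grows by at most \(2L^k\ell_i\) in direction \(i\), so the total growth after \(k\) steps is at most \(3L^k\ell_i\). The polymers of \(V^{(k)}\) thus cover at most \(7^dN_0\) different \(k\)-blocks, and
\[
\sum_P\|V^{(k)}_P\| \leq 7^dN_0\,2^{-k}\delta_0.
\]
It follows that \(\sum_k b_k\) converges and that \(\nu(e^{V^{(k)}}) \to 1\). Hence \(\nu(e^V)=\exp(\sum_kb_k) \neq 0\), which proves (i).

For (ii), let \(t \in \mathbb{C}\) satisfy \(|t|\,\|F\| \leq \delta_0e^{-|P|}/4\). Adding the term \(\log(1+tF)\), indexed by \(P\), to \(V\) gives an interaction of norm at most \(\delta_0\). By (i), we have \(\nu(e^V)+t\,\nu(Fe^V) \neq 0\) for all such \(t\), and this implies the desired bound.
\end{proof}

\section{Proof of the main result}\label{sec: proof}

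In this section, we prove Theorem~\ref{theorem: main} and Corollary~\ref{corollary: area law}. We first fix the remaining constants. Let \(\delta_0\) be given by Proposition~\ref{proposition: complex}, and choose \(\varepsilon>0\) so that
\begin{equation}\label{eq: epsilon}
6 \cdot 15^d\, e^{15^d}\varepsilon \leq \delta_0/2.
\end{equation}
Then choose \(A_0\) so large that Proposition~\ref{proposition: coupling} applies and \(\mathcal{E} \leq \delta_0\). By Lemma~\ref{lemma: scales}, \(A_0\) can be taken to be an absolute constant.

\begin{proof}[Proof of Theorem~\ref{theorem: main}]
\emph{Step 1: Choosing the vortices.} Some coset of \((2w\Z)^2\) in \(\Z^2\) contains at least \(\area(\gamma)/(4w^2)\) points \(a\) with \(\wind_a(\gamma)=\pm1\). Let \(\mathcal{A}\) consist of those of these points that are at distance greater than \(w\) from the projection of \(\gamma\). Since \(\gamma\) can be divided into at most \(|\gamma|/w+1\) arcs of length at most \(w\), we have
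\begin{equation}\label{eq: number of sheets}
|\mathcal{A}| \geq \frac{\area(\gamma)}{4w^2} - 9\Bigl(\frac{|\gamma|}{w}+1\Bigr).
\end{equation}
For the same reason, the blocks visited by \(\gamma\) form a \(0\)-polymer \(P_\gamma\) with
\begin{equation}\label{eq: size of loop}
|P_\gamma| \leq 2^d\Bigl(\frac{|\gamma|}{w}+1\Bigr).
\end{equation}
The function \(W_\gamma\) is supported in \(P_\gamma\), and \(\|W_\gamma\| \leq \dim\pi\).

\emph{Step 2: Each vortex gains a factor three.} Fix \(r \geq 4\), and let \(S_a\) and \(U_a\) be given by Proposition~\ref{proposition: coupling}. For \(z \in \mathbb{C}^{\mathcal{A}}\), define
\[
\Phi(z) \coloneqq \frac{\nu\bigl(W_\gamma\, e^{\sum_a z_aU_a}\bigr)}{\nu\bigl(e^{\sum_a z_aU_a}\bigr)}.
\]
Each block contains at most one tile of the chosen sheets. By Proposition~\ref{proposition: coupling}(ii) and~\eqref{eq: epsilon}, if \(|z_a| \leq 6\) for all \(a\), then \(\sum_az_aU_a\) is a \(0\)-interaction with \(\|\sum_az_aU_a\|_{0,1} \leq \delta_0/2\). By Proposition~\ref{proposition: complex}, the function \(\Phi\) is therefore holomorphic on this polydisc, and bounded there by \(C\dim\pi \cdot e^{|P_\gamma|}\).

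If \(\phi\) is holomorphic in the disc of radius six, the Schwarz lemma gives \(|\phi(1)-\phi(0)| \leq \frac13\sup|\phi|\). We apply this in each variable in turn. By Proposition~\ref{proposition: coupling}(iii), the value of \(\Phi\) at the indicator vector of \(I \subseteq \mathcal{A}\) is \(\mu^{S_I}(W_\gamma)\). We thus obtain
\begin{equation}\label{eq: alternating sum}
\Bigl| \sum_{I \subseteq \mathcal{A}}(-1)^{|I|}\mu^{S_I}(W_\gamma) \Bigr| \leq C\dim\pi \cdot e^{|P_\gamma|}\,3^{-|\mathcal{A}|}.
\end{equation}
The right-hand side does not depend on \(r\).

\emph{Step 3: Evaluating the alternating sum.} Let \(\Lambda\) be a cube containing \(\gamma\). By Proposition~\ref{proposition: coupling}(i), if \(r\) is large, then \(S_I\) contains every plaquette of \(\bigcup_{a \in I}\Sigma_a\) that meets \(\Lambda\). Let \(\theta_I\) be the composition of the maps \(\theta_a\) with \(a \in I\). Applying the change of variables in Lemma~\ref{lemma: change of variables} to each sheet, we get
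\[
\E^{S_I}_\Lambda W_\gamma(\eta) = \prod_{a \in I}\omega^{-\wind_a(\gamma)} \cdot \E_\Lambda W_\gamma(\theta_I\eta).
\]
By~\eqref{eq: additive mixing}, the last factor tends to \(\langle W_\gamma\rangle\) uniformly in \(\eta\) as \(\Lambda\) increases to \(\Z^d\). Since \(\mu^{S_I}(W_\gamma)=\mu^{S_I}(\E^{S_I}_\Lambda W_\gamma)\), it follows that, as \(r \to \infty\), the left-hand side of~\eqref{eq: alternating sum} tends to
\[
|\langle W_\gamma\rangle| \prod_{a \in \mathcal{A}}\bigl|1-\omega^{-\wind_a(\gamma)}\bigr|.
\]
By~\eqref{eq: omega}, every factor in the product is at least one. Together with~\eqref{eq: number of sheets} and~\eqref{eq: size of loop}, this yields
\[
|\langle W_\gamma\rangle| \leq C\dim\pi \cdot e^{|P_\gamma|-|\mathcal{A}|} \leq C\dim\pi \cdot \exp\Bigl(C\,\frac{|\gamma|}{w}-\frac{\area(\gamma)}{4w^2}\Bigr).
\]
Since \(cw_* \leq w \leq Cw_*\), this proves~\eqref{eq: main}.
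\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary: area law}]
Let \(C\) and \(c\) be the constants in~\eqref{eq: main}, and choose \(t \in (0,1)\) so small that \(tC/w_* \leq (1-t)e^{-4d\beta}/(6d)\). Raise~\eqref{eq: main} to the power \(t\), raise the bound in Lemma~\ref{lemma: perimeter} to the power \(1-t\), and multiply the two. The total coefficient of \(|\gamma|\) in the exponent is then non-positive, and the corollary follows with \(c'=tc/w_*^2\).
\end{proof}

\end{document}
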